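\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Montgomery's large value conjecture over function fields]{A note on the failure of Montgomery's large value conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

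\begin{abstract}
Montgomery's large value conjecture predicts that a Dirichlet polynomial of length $N$ with bounded coefficients has size $N^\sigma$, where $\sigma>1/2$, at no more than $N^{2-2\sigma+o(1)}$ well-spaced points. Over $\F_q[t]$ the analogous bound follows from Weil's Riemann hypothesis when $\sigma>3/4$. We show that the analogue is nevertheless false: for every fixed $q$ and every $\sigma\in(1/2,7/12)$ the bound fails by a power of $N$, even for completely multiplicative coefficients taking the values $\pm1$.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns the frequency of large values of Dirichlet polynomials with bounded coefficients. The expected answer is given by a conjecture of Montgomery, which makes equally good sense over the integers and over the polynomial ring $\F_q[t]$. We disprove it over $\F_q[t]$, for every finite field $\F_q$.

We begin by recalling the situation over the integers. Let $\sigma>1/2$, $T\leq N^{O(1)}$ and $|b_j|\leq 1$. Montgomery's conjecture (see \cite[p.~142, Conjecture 2]{Montgomery} or \cite[Conjecture 1.5]{GM}) asserts that if $W\subseteq[0,T]$ is $1$-separated and
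\[
\Bigl|\sum_{N<j\leq 2N}b_j j^{i\xi}\Bigr|\geq N^\sigma\qquad\text{for all }\xi\in W,
\]
then $|W|\ll N^{2-2\sigma+\varepsilon}$. The mean value theorem gives this for $T\leq N$. Under the Lindel\"of hypothesis, the Hal\'asz--Montgomery method gives it for $\sigma>3/4$. For $\sigma\leq 3/4$ the conjecture is open even if one grants the Riemann hypothesis, although Guth and Maynard \cite{GM} have improved on the classical bounds for $\sigma>7/10$. Bourgain \cite{Bourgain} disproved an earlier version in which only the $\ell^2$ norm of the coefficients is bounded, and he connected the present version to the Kakeya problem. With bounded coefficients no counterexample has been found; see \cite[Section 3]{Guth}.

Now fix a power $q$ of a prime $p$. All implied constants may depend on $q$. Let $\cM$ be the set of monic polynomials in $\F_q[t]$, let $\cM_n$ consist of those of degree $n$, and let $\cP_n\subseteq\cM_n$ consist of the irreducible ones. Put $x=1/t$, and for $f\in\cM$ write
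\[
f^*\coloneqq f/t^{\deg f}\in 1+x\F_q[x].
\]
The residue classes of $1+x\F_q[x]$ modulo $x^{m+1}$ form a multiplicative group of order $q^m$. We denote its character group by $\cX_m$, so that $\cX_m\subseteq \cX_{m+1}$, and we set $\chi(f)\coloneqq\chi(f^*)$. These are the short interval characters of Hayes \cite{Hayes}. They are the standard counterparts of the functions $j\mapsto j^{i\xi}$ with $|\xi|\leq T$, where $T=q^m$. Throughout we write $N\coloneqq q^n$ and, for $a\colon\cM_n\to\mathbb{C}$,
\[
D_a(\chi)\coloneqq\sum_{f\in\cM_n}a(f)\chi(f).
\]
In this dictionary Montgomery's conjecture reads as follows.

\begin{conjecture}[Large value conjecture over function fields]\label{conj}
Let $\sigma\in(1/2,1]$, $\tau\geq1$ and $\varepsilon>0$. For all $n\geq 1$, $m\leq\tau n$ and $a\colon\cM_n\to\mathbb{C}$ with $|a|\leq1$, one has
\begin{equation}\label{eq:conj}
\#\{\chi\in\cX_m\colon |D_a(\chi)|\geq N^\sigma\}\ll_{\sigma,\tau,\varepsilon}N^{2-2\sigma+\varepsilon}.
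\end{equation}
\end{conjecture}

The classical mean and large value theorems carry over to this setting (see e.g.\ \cite[Section 4]{KMT}), and the Riemann hypothesis is a theorem of Weil. This gives the following standard cases of the conjecture, whose proof we include in Section~\ref{se:positive}.

\begin{proposition}\label{prop:positive}
The bound \eqref{eq:conj} holds, even with $\varepsilon=0$, if $\tau=1$ or $\sigma>3/4$.
\end{proposition}

Our main result is that Conjecture~\ref{conj} is false for every $q$ and every $\tau>1$.

\begin{theorem}[Failure of the large value conjecture]\label{th:main}
Let $q$ be a prime power, let $\sigma\in(1/2,7/12)$, and let $\tau>1$. There exist $\delta=\delta(q,\sigma,\tau)>0$ and a completely multiplicative function $\lambda\colon\cM\to\{-1,1\}$ such that, for all sufficiently large $n$,
\[
\#\Bigl\{\chi\in\cX_{\lfloor\tau n\rfloor}\colon\Bigl|\sum_{f\in\cM_n}\lambda(f)\chi(f)\Bigr|\geq N^\sigma\Bigr\}\geq N^{2-2\sigma+\delta}.
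\]
\end{theorem}

\begin{remark}
The elements of $\cX_m$ are also the Dirichlet characters of $\F_q[x]$ modulo $x^{m+1}$ that are trivial on $\F_q^\times$. Hence the version of the conjecture for Dirichlet characters to a single modulus fails as well.
\end{remark}

We deduce Theorem~\ref{th:main} from a statement in linear algebra. Write $\cR_L\coloneqq\F_q[x]/(x^L)$, and identify a polynomial $k$ with the operator of multiplication by $k$.

\begin{theorem}[Many translates of small rank]\label{th:rank}
Let $\varepsilon\in(0,1)$. There exists $\delta_0=\delta_0(q,\varepsilon)>0$ with the following property. For every sufficiently large $L$ there are an $\F_q$-linear map $\Theta\colon\cR_L\to\cR_L$ and a set $\cK\subseteq\F_q[x]$ of at least $q^{\delta_0L}$ polynomials of degree less than $\varepsilon L$ such that
\[
\rank(\Theta+k)\leq(2/3+\varepsilon)L\qquad\text{for all }k\in\cK.
\]
\end{theorem}

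The graph of $\Theta$ has full projection under $(X,Y)\mapsto X$, but small projection under $(X,Y)\mapsto Y+kX$ for each slope $k\in\cK$. It is thus a configuration of the kind studied in the arithmetic Kakeya problem \cite{KT,GR}. Examples with boundedly many slopes are easy to find. If $q=e^3$ for an integer $e$, one can apply $z\mapsto-z^e$ to each coefficient and take $k=c^{e-1}$ with $c\in\F_q^\times$. This is the familiar example of a function on a finite field that determines few directions (cf.\ \cite{Redei}). The difficulty is to make the number of slopes a power of $|\cR_L|$ while their degrees stay small.

For this we use a tower of curves with many rational points, due to Garcia and Stichtenoth \cite{GS} and, in the Galois form that we need, to Stichtenoth \cite{Stichtenoth}. The idea of diagonalising multiplication by evaluation on such curves goes back to Chudnovsky and Chudnovsky \cite{CC}. Towers with many split primes have recently been used to turn local savings into power savings in the unit distance, sum-product and Elekes--R\'onyai problems \cite{Alon,BSSZ,Pohoata}. In our problem the slopes must be polynomials of small degree in the fixed ring $\F_q[x]$, so we need a way to return from a curve of large genus to the line. We do this by taking invariant functions on the square of the curve and restricting them to the graph of a power of Frobenius. This restriction loses no information, by a lemma from Bombieri's version \cite{Bombieri} of Stepanov's method.

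\begin{remark}
The Frobenius map is essential to the proof, and we obtain no counterexample over the integers. What Theorem~\ref{th:main} shows there is that a proof of Montgomery's conjecture would have to use something that fails in $\F_q[t]$. We also leave open whether \eqref{eq:conj} holds for $7/12\leq\sigma\leq3/4$, and whether the weaker bound $T^{2-2\sigma+\varepsilon}$, with $T=q^m\geq N$, holds for all $\sigma>1/2$.
\end{remark}

A survey of large value problems and of their relation to Kakeya sets can be found in \cite{Guth}.

\section{Outline of the proof of Theorem~\ref{th:main}}

Here we state the four lemmas that make up the argument and deduce Theorem~\ref{th:main}. Their proofs come in later sections. The first one supplies Galois covers of the line with small genus, many split places, and degree of any prescribed order of magnitude.

\begin{lemma}\label{le:curves}
Let $\ell$ be a power of $q$, let $F=\F_{\ell^2}$, and let $d_0\geq1$ be real. There is a finite Galois extension $E/\F_q(x)$ with full constant field $F$ such that, with $d\coloneqq[E:F(x)]$,
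\begin{enumerate}[(i)]
\item $d_0\leq d\leq\ell^2d_0$;
\item the genus of $E$ is at most $d$;
\item for each $\alpha\in\F_\ell^\times$, the place $x=\alpha$ of $F(x)$ splits completely in $E$.
\end{enumerate}
\end{lemma}

From these covers we build a first example with exponentially many slopes. This is the main step.

\begin{lemma}[Curves with many points give maps of small rank]\label{le:block}
Let $\varepsilon\in(0,1)$. There are a finite extension $F$ of $\F_q$ and a constant $C=C(q,\varepsilon)$ with the following property. For every real $d_0\geq1$ there exist an $\F_q$-subspace $B\subseteq F[x]$ with $1\leq\dim_{\F_q}B\leq Cd_0$, an $\F_q$-linear map $\theta\colon B\to B$, and a set $\cK\subseteq\F_q[x]$ of at least $q^{d_0-1}$ polynomials of degree less than $Cd_0$, such that
\[
\dim_{\F_q}\{\theta X+kX\colon X\in B\}\leq(2/3+\varepsilon)\dim_{\F_q}B\qquad\text{for all }k\in\cK.
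\]
\end{lemma}

The slopes in Lemma~\ref{le:block} need not have small degree compared with $\dim B$, and $B$ is not of the form $\cR_L$. We remedy both defects in Section~\ref{se:projection} by taking a direct sum of copies of $B$ and projecting it at random. This yields Theorem~\ref{th:rank}.

The next step is to cut $\cM_n$ into short intervals and to put a linear phase on each of them. Every piece of $D_a$ is then large along the analogue of an arithmetic progression, and $\Theta$ tells us how to make these progressions overlap.

\begin{lemma}[Maps of small rank give large values]\label{le:packets}
Let $n,h$ be integers with $n/2<h<n$. Let $\Theta\colon\cR_{h-1}\to\cR_{h-1}$ be a map, and let $\cK\subseteq\F_q[x]$ be a non-empty set of polynomials of degree less than $2h-n$. Suppose that $\Theta+k$ takes at most $Y$ values for each $k\in\cK$. Then there are a function $a$ supported on $\cP_n$ with $|a|\leq1$ and a set $W\subseteq\cX_{2h}$ such that
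\[
|W|\leq|\cK|Yq^h\qquad\text{and}\qquad\sum_{\chi\in W}|D_a(\chi)|^2\geq|\cK|\,|\cP_n|^2.
\]
\end{lemma}

This already contradicts \eqref{eq:conj} for some value of $\sigma$. The last lemma allows us to prescribe $\sigma$ and to take the coefficients to be signs.

\begin{lemma}\label{le:signs}
Let $\sigma\in(1/2,1)$ and $0<\delta\leq\sigma-1/2$. Let $n$ be sufficiently large in terms of $q,\sigma,\delta$, and let $n\leq m\leq2n$. Suppose that $a$ is supported on $\cP_n$, that $|a|\leq1$, and that $W\subseteq\cX_m$ satisfies
\begin{equation}\label{eq:mass}
\sum_{\chi\in W}|D_a(\chi)|^2\geq N^{2\delta}\max\{N^2,\,|W|N^{2\sigma}\}.
\end{equation}
Then there is a function $b\colon\cP_n\to\{-1,1\}$, extended by zero to $\cM_n$, such that $|D_b(\chi)|\geq N^\sigma$ for at least $2N^{2-2\sigma+\delta}$ characters $\chi\in\cX_m$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main} assuming Theorem~\ref{th:rank} and Lemmas~\ref{le:packets} and~\ref{le:signs}]
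Put
\[
\varepsilon\coloneqq\min\Bigl\{\frac{\tau-1}{3},\,\frac{7/6-2\sigma}{6}\Bigr\},\qquad
\delta\coloneqq\min\Bigl\{\varepsilon,\,\frac{\delta_0(q,\varepsilon)}{5},\,\sigma-\frac12\Bigr\},
\]
and note that $0<\varepsilon<1/36$. Let $n$ be large, and set $h=\lceil(1/2+\varepsilon)n\rceil$ and $m=2h$. Then $n/2<h<n$ and $n\leq m\leq\min\{\tau,2\}n$.

Apply Theorem~\ref{th:rank} with $L=h-1\in[n/2,n]$. The resulting set $\cK$ has at least $N^{\delta_0/2}$ elements, all of degree less than $\varepsilon n\leq 2h-n$. So Lemma~\ref{le:packets} applies with $Y=q^{(2/3+\varepsilon)h}$. As $|\cP_n|\geq N/(2n)$, it gives $a$ and $W$ with
\[
|W|\leq|\cK|q^{(5/3+\varepsilon)h}\leq|\cK|N^{5/6+3\varepsilon}
\qquad\text{and}\qquad
\sum_{\chi\in W}|D_a(\chi)|^2\geq\frac{|\cK|N^2}{4n^2}.
\]
Since $\delta_0/2>2\delta$ and $7/6-3\varepsilon\geq2\sigma+3\varepsilon>2\sigma+2\delta$, condition \eqref{eq:mass} holds. Let $b_n\colon\cP_n\to\{-1,1\}$ be the function given by Lemma~\ref{le:signs}.

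We define $\lambda$ on $\cP_n$ by recursion on $n$, taking $\lambda=1$ on $\cP_n$ when $n$ is too small for the above. Once $\lambda$ is fixed on the irreducibles of degree less than $n$, the sum
\[
Z(\chi)\coloneqq\sum_{f\in\cM_n\setminus\cP_n}\lambda(f)\chi(f)
\]
is determined. For each $\chi$, at least one of $|Z(\chi)\pm D_{b_n}(\chi)|$ is at least $|D_{b_n}(\chi)|$. Hence one of the two choices $\lambda|_{\cP_n}=\pm b_n$ gives $|\sum_{f\in\cM_n}\lambda(f)\chi(f)|\geq N^\sigma$ for at least $N^{2-2\sigma+\delta}$ characters in $\cX_m\subseteq\cX_{\lfloor\tau n\rfloor}$.
\end{proof}

\section{Auxiliary results}

Besides the Riemann--Roch theorem and the Hurwitz formula, we rely on three known results. We start with the Galois closure of the Garcia--Stichtenoth tower.

\begin{lemma}\label{le:tower}
Let $\ell$ be a power of $p$ and let $F=\F_{\ell^2}$. Let $x_0$ be transcendental over $F$, and define $x_1,x_2,\dotsc$ and $w,z$ by
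\[
x_{i+1}^\ell+x_{i+1}=\frac{x_i^\ell}{x_i^{\ell-1}+1},\qquad w=x_0^\ell+x_0,\qquad z=w^{\ell-1}.
\]
For $j\geq1$, the extension $F(x_0,\dotsc,x_{j-1})/F(z)$ is separable of degree $(\ell-1)\ell^j$, and its Galois closure $E_j$ has the following properties.
\begin{enumerate}[(i)]
\item The full constant field of $E_j$ is $F$.
\item The degree $[E_j:F(w)]$ is a power of $p$ and is at least $\ell^j$.
\item The place $z=1$ of $F(z)$ splits completely in $E_j$.
\item The genus of $E_j$ is at most $[E_j:F(w)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are parts a), d), e) and h) of \cite[Theorem 1.7]{Stichtenoth}. The construction of $E_j$ and the degree of $F(x_0,\dotsc,x_{j-1})/F(z)$ are given in \cite[Section 2]{Stichtenoth}.
\end{proof}

We also need a concentration inequality.

\begin{lemma}\label{le:hoeffding}
Let $Z_1,\dotsc,Z_J$ be independent complex random variables with mean zero and $|Z_j|\leq1$. For any $u>0$,
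\[
\mathbb{P}\bigl(|Z_1+\dotsb+Z_J|\geq u\sqrt J\bigr)\leq4\exp(-u^2/4).
\]
\end{lemma}

\begin{proof}
Apply Hoeffding's inequality \cite[Theorem 2]{Hoeffding} to the real and imaginary parts.
\end{proof}

The following Lindel\"of bound is used only for Proposition~\ref{prop:positive}.

\begin{lemma}\label{le:lindelof}
Let $\tau\geq1$, $\varepsilon\in(0,1)$ and $m\leq\tau n$. For every non-trivial $\chi\in\cX_m$,
\[
\sum_{f\in\cM_n}\chi(f)\ll_{\tau,\varepsilon}N^{1/2+2\varepsilon}.
\]
\end{lemma}

\begin{proof}
By Weil's theorem, $L(z,\chi)=\sum_{f\in\cM}\chi(f)z^{\deg f}$ is a polynomial of degree less than $m$ whose inverse roots have modulus at most $q^{1/2}$ (see e.g.\ \cite[Section 2.1]{Gorodetsky}). Together with the Euler product, this gives $\log L(z,\chi)=\sum_{j\geq1}c_jz^j/j$ with
\[
|c_j|\leq\min\{q^j,mq^{j/2}\}\leq m^{1-\varepsilon}q^{j(1+\varepsilon)/2}.
\]
Thus $\log L(z,\chi)\ll_\varepsilon m^{1-\varepsilon}$ on the circle $|z|=q^{-1/2-\varepsilon}$. Cauchy's formula on this circle finishes the proof.
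\end{proof}

\section{Galois covers of prescribed degree --- proof of Lemma~\ref{le:curves}}

We need to check that the fields of Lemma~\ref{le:tower} are Galois over $\F_q(w)$, and to fill the gaps between their degrees.

\begin{proof}[Proof of Lemma~\ref{le:curves}]
We use the notation of Lemma~\ref{le:tower}, identifying $x$ with $w$. Fix $j\geq1$ with $\ell^j\geq d_0$.

The defining equations are separable and have coefficients in $\F_p$. Hence the extension $\F_q(x_0,\dotsc,x_{j-1})/\F_q(z)$ is separable of degree at most $(\ell-1)\ell^j$. Let $\mu(Y)$ be the minimal polynomial of a primitive element. That element has degree $(\ell-1)\ell^j$ over $F(z)$, so $\mu$ remains irreducible over $F(z)$. Therefore $E_j$ is the splitting field of $\mu(Y)(Y^{\ell^2}-Y)$ over $\F_q(z)$. In particular it is Galois over $\F_q(x)$.

Let $H=\Gal(E_j/\F_q(x))$ and $H_0=\Gal(E_j/F(x))$. Then $H_0$ is a normal $p$-subgroup of $H$ of index $[F:\F_q]$. Take a maximal chain
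\[
H_0\supsetneq H_1\supsetneq\dotsb\supsetneq H_s=\{1\}
\]
of normal subgroups of $H$. Each $H_i/H_{i+1}$ is a non-trivial normal subgroup of the $p$-group $H_0/H_{i+1}$, so it contains an element of order $p$ that is central in $H_0/H_{i+1}$. This element has at most $[F:\F_q]$ conjugates in $H/H_{i+1}$. They commute with each other, and by maximality of the chain they generate $H_i/H_{i+1}$. Hence
\[
[H_i:H_{i+1}]\leq p^{[F:\F_q]}\leq\ell^2.
\]

Let $i$ be the least index with $[H_0:H_i]\geq d_0$, and let $E$ be the fixed field of $H_i$. Then $E/\F_q(x)$ is Galois, its full constant field is $F$, and (i) holds. The Hurwitz formula gives
\[
g(E)-1\leq\frac{g(E_j)-1}{[E_j:E]}<d,
\]
which is (ii). Finally, the places of $F(x)$ above $z=1$ are the places $x=\alpha$ with $\alpha\in\F_\ell^\times$. They split completely in $E_j$ and hence in $E$.
\end{proof}

\section{From curves with many points to maps of small rank --- proof of Lemma~\ref{le:block}}

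We shall construct a ring with two useful homomorphisms. One of them maps onto a large power of $F$, where we can work one coordinate at a time. The other maps to $F[x]$ and is injective on the elements that we use.

\begin{proof}[Proof of Lemma~\ref{le:block}]
For a positive integer $\nu$, put
\[
e=q^{2\nu},\qquad\ell=q^{3\nu},\qquad F=\F_{\ell^2}=\F_{e^3},\qquad r=\ell-1-3e.
\]
Since $r/\ell\to1$ as $\nu\to\infty$, we can fix $\nu=\nu(q,\varepsilon)$ so that $r>3$ and
\begin{equation}\label{eq:choice}
\frac{3(\ell-1)^2-(r-3)^2}{3r^2}\leq\frac23+\varepsilon.
\end{equation}
Let $E$ and $d$ be given by Lemma~\ref{le:curves}. Write $\Gamma=\Gal(E/\F_q(x))$ and $G=\Gal(E/F(x))$, so that $G$ is a normal subgroup of $\Gamma$ of order $d$.

\medskip
\textbf{Step 1: Functions on the curve.}
Let $\mathfrak{D}$ be the pole divisor of $x$ in $E$, which has degree $d$. For $j\geq0$ let $V_j$ be the Riemann--Roch space of $j\mathfrak{D}$. These $F$-spaces are nested and stable under $\Gamma$. They satisfy $V_iV_j\subseteq V_{i+j}$, so their union $\cO$ is a ring. The $G$-invariant elements of $V_j$ are the polynomials in $F[x]$ of degree at most $j$. A non-zero element of $V_j$ has at most $jd$ zeros, counted with multiplicity.

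Enumerate $\F_\ell^\times=\{\alpha_1,\dotsc,\alpha_{\ell-1}\}$. For $1\leq s\leq\ell-1$, let $S_s$ be the set of places of $E$ above $x=\alpha_1,\dotsc,x=\alpha_s$. By Lemma~\ref{le:curves}(iii), it consists of $sd$ places of degree one, and $G$ acts freely on it. We claim that
\begin{equation}\label{eq:interpolate}
\text{the evaluation map }V_{s+2}\to F^{S_s}\text{ is surjective.}
\end{equation}
Indeed, its kernel is the Riemann--Roch space of $(s+2)\mathfrak{D}-\sum_{P\in S_s}P$. This divisor has degree $2d>2g(E)-2$, so by the Riemann--Roch theorem the kernel has codimension $sd$.

\medskip
\textbf{Step 2: Invariant functions on the square of the curve.}
The group $\Gamma$ acts on $\cO\otimes_F\cO$ by ring automorphisms through $\gamma(u\otimes v)=\gamma u\otimes\gamma v$, and the action of $G$ is $F$-linear. Define
\[
A_j\coloneqq(V_j\otimes_FV_j)^G,\qquad A\coloneqq\bigcup_{j\geq0}A_j.
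\]
The $F$-spaces $A_j$ are nested and satisfy $A_iA_j\subseteq A_{i+j}$. They are stable under $\Gamma$ because $G$ is normal.

We evaluate elements of $\cO\otimes_F\cO$ at $(P,P')\in S_s\times S_s$ by the rule $(u\otimes v)(P,P')=u(P)v(P')$. Elements of $A$ are constant on the orbits of the diagonal action of $G$. Writing $\Omega_s$ for the set of these orbits, we obtain a homomorphism of $F$-algebras
\[
\ev_s\colon A\to F^{\Omega_s},\qquad\text{where }|\Omega_s|=s^2d.
\]
It has the following two properties.
\begin{enumerate}[(a)]
\item We have $\ev_s(A_{s+2})=F^{\Omega_s}$.
\item If $j<s$ and $\Phi\in A_j\setminus\{0\}$, then $\ev_s(\Phi)$ has at least $(s-j)^2d$ non-zero coordinates.
\end{enumerate}

For (a), take $P,P'\in S_s$. By \eqref{eq:interpolate} there are $u,v\in V_{s+2}$ that agree on $S_s$ with the indicator functions of $P$ and $P'$ respectively. Since $G$ acts freely, $\ev_s$ maps $\sum_{\gamma\in G}\gamma u\otimes\gamma v\in A_{s+2}$ to the indicator function of the orbit of $(P,P')$.

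For (b), write $\Phi=\sum_iu_i\otimes v_i$ with $u_i,v_i\in V_j$, where the $v_i$ are linearly independent and $u_1\neq0$. There are at least $(s-j)d$ places $P\in S_s$ with $u_1(P)\neq0$. For each of them $\sum_iu_i(P)v_i$ is a non-zero element of $V_j$, so it is non-zero at no fewer than $(s-j)d$ places $P'\in S_s$. Thus $\Phi$ is non-zero on at least $(s-j)^2d^2$ pairs, and each orbit consists of $d$ pairs.

Taking $s=1$ in (a), and $s=\ell-1$, $j=\ell-2$ in (b), we find that
\begin{equation}\label{eq:dims}
\dim_FA_3\geq d\qquad\text{and}\qquad\dim_FA_{\ell-2}\leq(\ell-1)^2d.
\end{equation}

\medskip
\textbf{Step 3: A saving in each coordinate.}
By (a) there is an $F$-subspace $B_0\subseteq A_{r+2}$ that $\ev_r$ maps bijectively onto $F^{\Omega_r}$. Thus $|B_0|=e^{3r^2d}$. Define $\theta_0\colon B_0\to B_0$ by
\[
\ev_r(\theta_0X)=-\ev_r(X)^e.
\]
This map is $\F_q$-linear, as $e$ is a power of $q$. For $\Phi\in A_3\setminus\{0\}$, consider the $\F_q$-space
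\[
I_\Phi\coloneqq\{\theta_0X+\Phi^{e-1}X\colon X\in B_0\}.
\]
It is contained in $A_{\ell-2}$, because $r+2+3(e-1)=\ell-2$.

Write $\ev_r(\Phi)=(c_\omega)_{\omega\in\Omega_r}$. Then $\ev_r(I_\Phi)$ is the product over $\omega$ of the images of the additive maps
\[
F\to F,\qquad z\mapsto c_\omega^{e-1}z-z^e.
\]
When $c_\omega\neq0$, the kernel of this map is $c_\omega\F_e$, which has $e$ elements. By (b) this happens for at least $(r-3)^2d$ orbits $\omega$, and so
\[
|\ev_r(I_\Phi)|\leq e^{3r^2d-(r-3)^2d}.
\]
On the other hand, by (a) and \eqref{eq:dims}, the kernel of $\ev_r$ on $A_{\ell-2}$ has at most $e^{3(\ell-1)^2d-3r^2d}$ elements. Multiplying these two bounds and using \eqref{eq:choice}, we get
\begin{equation}\label{eq:image}
|I_\Phi|\leq e^{(3(\ell-1)^2-(r-3)^2)d}\leq|B_0|^{2/3+\varepsilon}.
\end{equation}

\medskip
\textbf{Step 4: Restriction to the graph of Frobenius.}
Let $Q$ be the least power of $\ell^2$ that exceeds $\ell d$, so that $Q\leq\ell^3d$. The map $v\mapsto v^Q$ is an endomorphism of the $F$-algebra $\cO$. Hence
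\[
\iota\colon\cO\otimes_F\cO\to\cO,\qquad\iota(u\otimes v)=uv^Q,
\]
is a homomorphism of $F$-algebras, and it commutes with the action of $\Gamma$. It maps $A_j$ to $G$-invariant elements of $V_{j(Q+1)}$, that is,
\begin{equation}\label{eq:degree}
\iota(A_j)\subseteq\{X\in F[x]\colon\deg X\leq j(Q+1)\}.
\end{equation}

Moreover, $\iota$ is injective on $V_\ell\otimes_FV_\ell$. The argument is that of \cite{Bombieri}. Fix $P\in S_1$. As $P$ has degree one, $V_\ell$ has a basis $(u_i)$ whose elements vanish to distinct orders at $P$. These orders lie in $[0,\ell d]\subseteq[0,Q)$. Hence, for any $v_i\in V_\ell$, the non-zero terms of $\sum_iu_iv_i^Q$ have orders at $P$ that are distinct modulo $Q$. The sum can therefore vanish only if every $v_i$ is zero.

We may now define
\[
B\coloneqq\iota(B_0),\qquad\theta(\iota(X))\coloneqq\iota(\theta_0X)\quad(X\in B_0),
\]
and
\[
\cK\coloneqq\{\iota(\Phi)^{e-1}\colon\Phi\in A_3\setminus\{0\},\ \iota(\Phi)\in\F_q[x]\}.
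\]
For $k=\iota(\Phi)^{e-1}\in\cK$ we have $(\theta+k)B=\iota(I_\Phi)$, so \eqref{eq:image} gives the required bound on its dimension. Also $\dim_{\F_q}B=6\nu r^2d$, and by \eqref{eq:degree} the elements of $\cK$ have degree at most $3(e-1)(\ell^3d+1)$. Since $d\leq\ell^2d_0$, both quantities are less than $Cd_0$ for a suitable $C=C(q,\varepsilon)$.

It remains to count the slopes. By \eqref{eq:dims}, the $F$-space $\iota(A_3)\subseteq F[x]$ has dimension at least $d$. It is stable under $\Gamma$, which acts on the coefficients of polynomials in $F[x]$ through its quotient $\Gal(F/\F_q)$. The reduced echelon basis of $\iota(A_3)$ with respect to the monomials is unique, so it is fixed by $\Gal(F/\F_q)$ and lies in $\F_q[x]$. Thus $\iota(A_3)\cap\F_q[x]$ has dimension at least $d$ over $\F_q$, and it contains at least $q^{d-1}$ monic polynomials. Their $(e-1)$th powers are distinct, whence $|\cK|\geq q^{d_0-1}$.
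\end{proof}

\section{Random projection and proof of Theorem~\ref{th:rank}}\label{se:projection}

Taking powers of an example and projecting at random are standard devices in the arithmetic Kakeya problem; compare \cite{GR}. The point to watch here is that the carries cost only $\deg k$ dimensions, however many copies we use.

\begin{proof}[Proof of Theorem~\ref{th:rank}]
Apply Lemma~\ref{le:block} with $\varepsilon/4$ in place of $\varepsilon$ and with $d_0=\varepsilon L/(4C)$, which is at least $2$ for large $L$. We obtain $B,\theta,\cK$ such that $\beta\coloneqq\dim_{\F_q}B\leq\varepsilon L/4$ and all elements of $\cK$ have degree less than $\varepsilon L/4$. Furthermore $|\cK|\geq q^{\delta_0L}$ with $\delta_0=\varepsilon/(8C)$.

Let $j=\lceil L/\beta\rceil$, and let $\theta$ act on each coordinate of $B^j\subseteq F[x]^j$. Choosing a basis of $F$ over $\F_q$, we identify the $\F_q[x]$-module $F[x]^j$ with $\F_q[x]^J$, where $J=j[F:\F_q]$. Fix an $\F_q$-subspace $B'\subseteq B^j$ of dimension exactly $L$. For $k\in\cK$ we have
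\begin{equation}\label{eq:sum}
\dim_{\F_q}(\theta+k)B'\leq\Bigl(\frac23+\frac\varepsilon4\Bigr)j\beta\leq\Bigl(\frac23+\frac\varepsilon4\Bigr)\Bigl(1+\frac\varepsilon4\Bigr)L\leq\Bigl(\frac23+\frac\varepsilon2\Bigr)L.
\end{equation}

For a Laurent polynomial $g\in\F_q[x,x^{-1}]$, let $[g]\in\cR_L$ be the sum of its terms with exponents in $[0,L)$. Let $\Delta$ be the largest degree of a coordinate of an element of $B'$. Choose $g_1,\dotsc,g_J$ independently and uniformly among the Laurent polynomials with exponents in $[-\Delta,L)$, and define the $\F_q$-linear map
\[
\varphi\colon\F_q[x]^J\to\cR_L,\qquad\varphi(X)=[g_1X_1+\dotsb+g_JX_J].
\]
If $X\in B'$ is non-zero, then some coordinate has the form $X_i=x^su$ with $0\leq s\leq\Delta$ and $u(0)\neq0$. As $u$ is invertible in $\cR_L$, the linear map $g_i\mapsto[g_iX_i]$ is onto $\cR_L$, even when the exponents of $g_i$ are restricted to $[-s,L-s)$. So $\varphi(X)$ is uniformly distributed in $\cR_L$. The expected number of non-zero $X\in B'$ with $\varphi(X)=0$ is therefore $(q^L-1)/q^L<1$, and we can fix the $g_i$ so that $\varphi$ maps $B'$ bijectively onto $\cR_L$. Define $\Theta$ by
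\[
\Theta(\varphi(X))=\varphi(\theta X)\qquad(X\in B').
\]

Let $k\in\cK$. If $g_-$ denotes the part of $g$ with negative exponents, then $[kg]-k[g]=[kg_-]$ in $\cR_L$. The right-hand side lies in the span $U_k$ of the monomials $x^i$ with $0\leq i<\deg k$. Consequently
\[
(\Theta+k)\varphi(X)\in\varphi(\theta X+kX)+U_k\qquad(X\in B').
\]
By \eqref{eq:sum}, the rank of $\Theta+k$ is at most $(2/3+\varepsilon/2)L+\deg k\leq(2/3+\varepsilon)L$.
\end{proof}

\section{From maps of small rank to large values --- proof of Lemma~\ref{le:packets}}

We adapt Bourgain's wave packet construction \cite{Bourgain} (see also \cite[Section 9]{Guth}). Over $\F_q[t]$ a character is exactly linear on a sufficiently short interval, so no error terms arise.

\begin{proof}[Proof of Lemma~\ref{le:packets}]
Fix a non-trivial additive character $\psi$ of $\F_q$. For $g\in\F_q[[x]]$, let $\Psi(g)$ be the value of $\psi$ at the coefficient of $x^{2h}$ in $g$.

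If $w,w'\in x^{h+1}\F_q[[x]]$, then $(1+w)(1+w')\equiv1+w+w'\pmod{x^{2h+1}}$. Hence, for each $\chi\in\cX_{2h}$, there is a unique $y(\chi)\in\cR_h$ such that
\begin{equation}\label{eq:linear}
\chi(1+w)=\Psi(y(\chi)w)\qquad\text{for all }w\in x^{h+1}\F_q[[x]].
\end{equation}
The map $\chi\mapsto y(\chi)$ records the restriction of $\chi$ to a subgroup of order $q^h$ and index $q^h$. It therefore takes every value in $\cR_h$ exactly $q^h$ times.

Let $\mathcal{U}$ be the set of the $q^h$ polynomials in $1+x\F_q[x]$ of degree at most $h$. For $f\in\cM_n$ we can write uniquely
\[
f^*=u+v,\qquad u\in\mathcal{U},\quad x^{h+1}\mid v,\quad\deg v\leq n.
\]
Let $\cP(u)$ be the set of $f\in\cP_n$ with a given $u$. Let $X_u$ be the class of $(u-1)/x$ in $\cR_{h-1}$, and put $y_u\coloneqq x\,\Theta(X_u)\in\cR_h$. We take
\[
W\coloneqq\{\chi\in\cX_{2h}\colon y(\chi)=y_u+ku\text{ for some }u\in\mathcal{U},\ k\in\cK\}.
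\]
In $\cR_h$ we have $y_u+ku=k+x\,(\Theta+k)(X_u)$. For fixed $k$ this takes at most $Y$ values, and so $|W|\leq|\cK|Yq^h$.

Let $(\eta_u)_{u\in\mathcal{U}}$ be independent uniform random signs. For $f\in\cP_n$ with $f^*=u+v$, set
\[
a(f)\coloneqq\eta_u\Psi(-y_uv/u).
\]
Since $\chi(f)=\chi(u)\chi(1+v/u)$, it follows from \eqref{eq:linear} that
\[
D_a(\chi)=\sum_{u\in\mathcal{U}}\eta_u\chi(u)\Sigma_u(\chi),\qquad\text{where}\quad\Sigma_u(\chi)\coloneqq\sum_{f\in\cP(u)}\Psi\bigl((y(\chi)-y_u)v/u\bigr).
\]
Suppose that $y(\chi)=y_u+ku$ with $k\in\cK$. Then each term of $\Sigma_u(\chi)$ equals $\Psi(kv)$, and this is $1$ because $\deg(kv)<(2h-n)+n=2h$. Thus $\Sigma_u(\chi)=|\cP(u)|$.

For fixed $u$, the elements $y_u+ku$ with $k\in\cK$ are distinct in $\cR_h$, since $u$ is invertible and $\deg k<2h-n<h$. Hence there are at least $|\cK|q^h$ characters $\chi\in W$ with $\Sigma_u(\chi)=|\cP(u)|$. By the orthogonality of the signs and the Cauchy--Schwarz inequality,
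\[
\mathbb{E}\sum_{\chi\in W}|D_a(\chi)|^2=\sum_{u\in\mathcal{U}}\sum_{\chi\in W}|\Sigma_u(\chi)|^2\geq|\cK|q^h\sum_{u\in\mathcal{U}}|\cP(u)|^2\geq|\cK|\,|\cP_n|^2.
\]
Some choice of the signs does at least as well as the average.
\end{proof}

\section{Prescribing the size of the large values --- proof of Lemma~\ref{le:signs}}

The idea is to superimpose random translates of $D_a$. This trades the size of the large values for their number, at almost no cost in the mean square.

\begin{proof}[Proof of Lemma~\ref{le:signs}]
By \eqref{eq:mass}, the characters with $|D_a(\chi)|<N^{\sigma+\delta}/2$ contribute at most a quarter of the sum there. We split the others into $O(n)$ dyadic ranges. This gives $V\in[N^{\sigma+\delta}/2,N]$ and $W_1\subseteq W$ such that $|D_a|\geq V$ on $W_1$ and $|W_1|V^2\gg N^{2+2\delta}/n$. As $V\leq N$, we may discard elements of $W_1$ to arrange in addition that $|W_1|V^2\leq N^{2+2\delta}$. Put
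\[
J\coloneqq\Bigl\lfloor\frac{V^2}{n^3N^{2\sigma}}\Bigr\rfloor.
\]
For large $n$ we have $J\geq1$, and so
\begin{equation}\label{eq:JW}
n^{-4}N^{2-2\sigma+2\delta}\ll J|W_1|\leq N^{2-2\sigma+2\delta}\leq q^m.
\end{equation}

Choose $\chi_1,\dotsc,\chi_J\in\cX_m$ independently and uniformly, and let $W_2=\bigcup_j\chi_j^{-1}W_1$. By the last inequality in \eqref{eq:JW},
\[
\mathbb{E}|W_2|=q^m\bigl(1-(1-|W_1|q^{-m})^J\bigr)\geq J|W_1|/2.
\]
We fix the $\chi_j$ so that $|W_2|\geq J|W_1|/2$. With independent uniform random signs $\eta_j$, define
\[
a'(f)\coloneqq\frac{a(f)}{n\sqrt J}\sum_{j=1}^J\eta_j\chi_j(f),\qquad\text{so that}\qquad D_{a'}(\chi)=\frac1{n\sqrt J}\sum_{j=1}^J\eta_jD_a(\chi\chi_j).
\]
If $\chi\in W_2$, then $|D_a(\chi\chi_j)|\geq V$ for some $j$. Whatever the other signs are, at least one of the two values of $\eta_j$ gives
\begin{equation}\label{eq:stilllarge}
|D_{a'}(\chi)|\geq\frac{V}{n\sqrt J}\geq n^{1/2}N^\sigma.
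\end{equation}
The expected proportion of $\chi\in W_2$ satisfying \eqref{eq:stilllarge} is thus at least $1/2$. Hence this proportion is at least $1/4$ with probability at least $1/3$. On the other hand, Lemma~\ref{le:hoeffding} shows that $|a'|\leq1$ everywhere with probability at least $1-4N\exp(-n^2/4)$. For large $n$ we can therefore fix the signs so that both events occur.

One of the real and imaginary parts of $a'$ is then a function $c\colon\cP_n\to[-1,1]$ with $|D_c(\chi)|\geq n^{1/2}N^\sigma/2$ on a set $W_3\subseteq W_2$ of size at least $J|W_1|/16$. Finally, choose $b(f)\in\{-1,1\}$ independently for $f\in\cP_n$, with mean $c(f)$. We apply Lemma~\ref{le:hoeffding} to the variables $(b(f)-c(f))\chi(f)/2$. With probability at least $1-4q^{2n}\exp(-n^2/4)>0$, we have
\[
|D_b(\chi)-D_c(\chi)|\leq2nN^{1/2}\qquad\text{for all }\chi\in\cX_m.
\]
For such $b$ and large $n$ we get $|D_b|\geq N^\sigma$ on $W_3$, and $|W_3|\geq2N^{2-2\sigma+\delta}$ by \eqref{eq:JW}.
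\end{proof}

\section{Proof of Proposition~\ref{prop:positive}}\label{se:positive}

The two cases come from orthogonality and from the Hal\'asz--Montgomery argument respectively.

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Let $W$ be the set of characters counted in \eqref{eq:conj}. If $\tau=1$, then $W\subseteq\cX_n$. The polynomials $f^*$ with $f\in\cM_n$ are distinct modulo $x^{n+1}$, so
\[
|W|N^{2\sigma}\leq\sum_{\chi\in\cX_n}|D_a(\chi)|^2=N\sum_{f\in\cM_n}|a(f)|^2\leq N^2.
\]

Now let $\sigma>3/4$, and fix $\varepsilon'>0$ with $3/2+2\varepsilon'<2\sigma$. For $\chi\in W$ choose $c_\chi$ of modulus one with $c_\chi D_a(\chi)=|D_a(\chi)|$. By the Cauchy--Schwarz inequality and Lemma~\ref{le:lindelof},
\[
|W|^2N^{2\sigma}\leq N\sum_{f\in\cM_n}\Bigl|\sum_{\chi\in W}c_\chi\chi(f)\Bigr|^2\leq|W|N^2+O_{\sigma,\tau}\bigl(|W|^2N^{3/2+2\varepsilon'}\bigr).
\]
For large $n$ the error term is at most half of the left-hand side, which gives $|W|\leq2N^{2-2\sigma}$. For bounded $n$ the trivial bound $|W|\leq N^\tau$ suffices.
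\end{proof}

\end{document}
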